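\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\G}{\mathcal G}
\newcommand{\W}{\mathcal W}
\newcommand{\X}{\mathcal X}
\newcommand{\CC}{\mathcal C}
\newcommand{\en}{\mathfrak e}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\newcommand{\step}[1]{\par\medskip\noindent{\em #1}\par\smallskip}

\begin{document}

\title[Ground states for magnetic vortices]{Constrained energy minimization and the Jaffe--Taubes conjecture on the minimality of magnetic vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
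We study the ground states of the magnetic Ginzburg--Landau (abelian Higgs) energy on the plane, that is, its minimizers among all fields of a given degree $n$. A conjecture of Jaffe and Taubes predicts that the radial vortex is the ground state for every $n\ne0$ when the coupling constant $\la$ is smaller than $1$, and for $n=\pm1$ when $\la>1$. We prove both assertions in the full range of $\la$. We also show that the ground state is unique and that minimizing sequences are compact, up to symmetries. For $\la<1$ the result holds for Higgs fields with any number of components, and so covers semilocal strings.
\end{abstract}

\maketitle

\section{Introduction}

Straight flux tubes in a superconductor, and strings in the abelian Higgs model, are described by the energy
\begin{equation}\label{energy}
E(\phi,A)=\int_{\R^2}\en,\qquad \en=\frac12|D\phi|^2+\frac12B^2+U(|\phi|),\qquad U(f)=\frac\la8(1-f^2)^2 .
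\end{equation}
Here $\phi$ is a complex field, $A$ is a vector potential, $D=\nabla-iA$ and $B=\curl A$. The cases $0<\la<1$ and $\la>1$ correspond to materials of type I and type II. A field of finite energy has a degree $n$, which counts its quanta of magnetic flux. We call \emph{ground state} a minimizer of $E$ among all fields of the same degree.

For every $n\neq0$ there is a radially symmetric critical point, the $n$-vortex, constructed by Plohr \cite{Pl} and by Berger and Chen \cite{BC}. For $\la=1$ the ground states are the solutions of the first order equations of Bogomolny \cite{Bo}, which were classified by Taubes \cite{T}. For $\la\ne1$, a conjecture going back to Jaffe and Taubes (\cite{JT}; see also \cite{PR,R}) predicts the following.
\begin{itemize}
\item[(i)] If $\la<1$, the $n$-vortex is the ground state for every $n\neq0$.
\item[(ii)] If $\la>1$, the vortices of degree $\pm1$ are the ground states of their degree.
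\item[(iii)] If $\la>1$ and $|n|\ge2$, there is no ground state.
\end{itemize}

The local version of the question was settled by Gustafson and Sigal \cite{GS}. They proved that the $n$-vortex is linearly stable in cases (i) and (ii), and unstable in case (iii); dynamical stability followed in \cite{G}. On the global question, Rivi\`ere \cite{R} proved (ii) and (iii) for sufficiently large $\la$. Uniqueness within the radial class was obtained in \cite{ABG} for large $\la$. Without magnetic field, the symmetry of degree one solutions is a theorem of Mironescu \cite{Mi}. For the analogous question on magnetic skyrmions see \cite{DMSS}. To our knowledge, (i) was open, and (ii) was open outside asymptotic regimes.

In this paper we prove (i) and (ii) for all values of $\la$, with uniqueness of the ground state. We do not prove (iii). In (i) we allow $\phi$ to take values in $\C^N$. For $N=2$ this is the semilocal model of Vachaspati and Ach\'ucarro \cite{VA}, whose strings were found numerically to be stable for $\la<1$ by Hindmarsh \cite{H}.

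For the compactness of minimizing sequences when $\la<1$, we follow the scheme that Adami, Noja and Visciglia \cite{ANV} used for the nonlinear Schr\"odinger equation with a point defect. A comparison with the problem at infinity excludes vanishing. A scaling shows that the least energy per unit of the constraint is strictly decreasing, and this turns non-vanishing into compactness. Here the degree plays the role of the mass. However, the degree cannot be changed by multiplying the field by a constant, and the field equations form a system in two variables. So both the scaling and the identification of the minimizers need a reduction to the radial problem.

For $\la<1$ we symmetrize the level sets of $|\phi|$ and keep the flux that each of them encloses. This lowers the energy of $|\phi|$, but it may raise the energy of the currents. We therefore obtain only a \emph{relaxed} radial functional, in which level curves may be longer than circles of the same area. The main point is that for $\la<1$ this freedom is of no use. The relaxed functional also has the scaling in $n$ that the compactness argument requires.

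For $\la>1$ we divide a solution by the vortex centred at one of its zeros, as in \cite{Mi}, and derive a Pohozaev identity for the quotient. The magnetic terms in this identity have no sign. We remove them with a nonlinear multiplier, which leaves an inequality for $|\phi|$ alone.

The paper is organized as follows. Section \ref{sec:results} states a compactness criterion and the two main theorems. They are proved in Sections \ref{sec:cc}, \ref{sec:I} and \ref{sec:II}. Appendix I collects facts on gauges and vorticity. Appendix II contains the analysis of the radial profiles.

\section{A Compactness Criterion and Applications to Magnetic Vortices}\label{sec:results}

We write $\langle z,w\rangle=\mathrm{Re}\sum_k\bar z_kw_k$ on $\C^N$. In the plane, $v\wedge w=v_1w_2-v_2w_1$ and $\nabla^\perp=(-\partial_2,\partial_1)$. Polar coordinates are $(r,\vartheta)$, with orthonormal frame $e_r,e_\tau$. Let
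$$\CC=\{(\phi,A)\in H^1_{loc}(\R^2;\C^N)\times H^1_{loc}(\R^2;\R^2):\ E(\phi,A)<\infty\}.$$
By \emph{symmetries} we mean translations and the gauge transformations $(\phi,A)\mapsto(e^{i\chi}\phi,A+\nabla\chi)$, $\chi\in H^2_{loc}$. The current, the vorticity and the degree are
$$J=\langle i\phi,D\phi\rangle,\quad \omega=\curl J+B=2\langle iD_1\phi,D_2\phi\rangle+(1-|\phi|^2)B,\quad \deg(\phi,A)=\frac1{2\pi}\int\omega .$$
The integral converges absolutely on $\CC$. For fields with the usual decay it equals the flux divided by $2\pi$. We never use that it is an integer, so for $n\in\R$ we set
$$I(n):=\inf\{E(\phi,A):\ (\phi,A)\in\CC,\ \deg(\phi,A)=n\},\qquad\inf\emptyset=+\infty .$$
The conjugation $(\phi,A)\mapsto(\bar\phi,-A)$ shows that $I(-n)=I(n)$, so we consider $n>0$.

Put $X(\phi,A)=\big(D\phi,B,\frac{\sqrt\la}2(1-|\phi|^2)\big)$. Then $E=\frac12\|X\|_{L^2}^2$, and the degree is a continuous function of $X\in L^2$. We say that a sequence \emph{converges in $\CC$} if it converges in $H^1_{loc}$ and the corresponding $X$ converge in $L^2(\R^2)$. We call it \emph{compact} if every subsequence has a further subsequence that converges in $\CC$ after applying symmetries. The following criterion is modelled on \cite[Theorem 2.1]{ANV}.

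\begin{thm}\label{thm:cc}
Let $\la>0$, $N\geq1$, $n>0$ and $\gamma=I(n)/n$. Assume that
\begin{equation}\label{hyp1}
\gamma<\pi,
\end{equation}
\begin{equation}\label{hyp2}
I(m)>\gamma m\ \text{ for }0<m<n,\qquad I(m)>I(n)\ \text{ for }m>n .
\end{equation}
Then every minimizing sequence for $I(n)$ is compact.
\end{thm}

To describe the ground states, consider the radial fields
\begin{equation}\label{radial}
\phi=F(r)e^{in\vartheta}\eta,\qquad A=(n-b(r))\nabla\vartheta,\qquad b(0)=n,
\end{equation}
where $\eta\in\C^N$ is a unit vector. Throughout the paper we write
$$p=F',\qquad q=\frac{Fb}r,\qquad h=-\frac{b'}r,\qquad Y=1-F^2 .$$
The energy of \eqref{radial} is $2\pi\G_1(F,b)$, where
$$\G_1(F,b)=\int_0^\infty\Big(\frac{p^2+q^2+h^2}2+U(F)\Big)r\,dr .$$
This functional makes sense for every real $n>0$, and we call $R(n)$ its infimum. By Proposition \ref{prop:radial} it has a unique minimizer with $F\ge0$. For integer $n$, the corresponding field \eqref{radial} is the \emph{$n$-vortex}.

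\medskip\noindent
1. We first treat the type I regime.

\begin{thm}\label{thm:I}
Let $0<\la<1$ and $N\ge1$, and let $n$ be a positive integer. Then
\begin{itemize}
\item[a)] every minimizing sequence for $I(n)$ is compact;
\item[b)] $I(n)=2\pi R(n)$, and up to symmetries the minimizers are exactly the $n$-vortices;
\item[c)] $I(n+m)<I(n)+I(m)$ for every positive integer $m$.
\end{itemize}
\end{thm}

\noindent
2. In the type II regime the corresponding result concerns the degree one.

\begin{thm}\label{thm:II}
Let $\la\ge1$ and $N=1$. Then
\begin{itemize}
\item[a)] every minimizing sequence for $I(1)$ is compact;
\item[b)] $I(1)=2\pi R(1)$, and up to symmetries the $1$-vortex is the only minimizer.
\end{itemize}
\end{thm}

\begin{remark}
Together with the known case $\la=1$ and the instability result of \cite{GS}, these theorems show that for $N=1$ the $n$-vortex is a ground state if and only if $\la\le1$ or $|n|=1$. By the argument of Cazenave and Lions \cite{CL}, statements a) and b) also give orbital stability under any evolution that preserves the degree and does not increase $E$.
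\end{remark}

\section{Proof of Theorem \ref{thm:cc}}\label{sec:cc}

Let $(\phi_j,A_j)$ be a minimizing sequence, and put $f_j=|\phi_j|$ and $g_j=(1-f_j)_+$. Since $|\nabla f_j|\le|D\phi_j|$, the sequence $g_j$ is bounded in $H^1(\R^2)$. Weak limits are taken as in Subsection \ref{sub:gauge}.

Fix $\tau\in(0,1)$ with $\pi\tau^2>\gamma$. Lemma \ref{lem:vort} with $\theta=\mathbf 1_{(0,\tau)}$ gives, for every Lipschitz $\zeta:\R^2\to[0,1]$,
\begin{equation}\label{local}
\frac{\tau^2}2\Big|\int\zeta\omega_j\Big|\le\int\zeta\en_j+C\,\big|\{f_j<\tau,\ \zeta>0\}\big|^{1/2}+C\|\nabla\zeta\|_\infty .
\end{equation}
On each square $S$ of the unit grid, the Gagliardo--Nirenberg inequality gives
\begin{equation}\label{GN}
|\{f_j<\tau\}\cap S|\le C\int_Sg_j^4\le C\|g_j\|_{L^2(S)}^2\|g_j\|_{H^1(S)}^2 .
\end{equation}

\step{First step: after translations, the weak limit is not trivial}
Take $\zeta=1$ in \eqref{local}. Since $\pi\tau^2n>I(n)$, the measure of $\{f_j<\tau\}$ stays away from zero. By \eqref{GN}, so does $\sup_S\|g_j\|_{L^2(S)}$. After translations we thus obtain a weak limit with energy $E_0>0$. Let $n_0$ be its degree.

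\step{Second step: $I(n)\ge E_0+\gamma|n-n_0|$}
Fix $\ep>0$. The number of squares with $\|g_j\|^2_{L^2(S)}>\ep$ is bounded. Along a subsequence, they stay within a bounded distance of points $x_j^0=0,x_j^1,\dots,x_j^M$ whose mutual distances diverge. Let $E_i$ and $n_i$ be the energy and the degree of a weak limit of the fields recentred at $x_j^i$.

Let $0\le\chi\le1$ be a smooth compactly supported function equal to $1$ on the unit disc. Apply \eqref{local} to $\zeta=1-\sum_i\chi((x-x_j^i)/\ell)$. For large $\ell$ and then large $j$, the measure in \eqref{local} is at most $C\ep$, by \eqref{GN}. Near each $x_j^i$ the energy is lower semicontinuous and the vorticity converges in distributions. Letting $j\to\infty$ and then $\ell\to\infty$, we get
$$I(n)\ge\sum_{i=0}^ME_i+\gamma\Big|n-\sum_{i=0}^Mn_i\Big|-C\sqrt\ep .$$
Since $E_i\le I(n)$, assumption \eqref{hyp2} gives $|n_i|\le n$ and then $E_i\ge\gamma|n_i|$. We use this for $i\ge1$ and let $\ep\to0$.

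\step{Third step: conclusion}
The second step gives $0<E_0\le\gamma n_0$ and $E_0\le I(n)$. Since $I(n_0)\le E_0$, assumption \eqref{hyp2} forces $n_0=n$ and $E_0=I(n)$. Hence the norms of $X(\phi_j,A_j)$ converge to the norm of the weak limit, and the sequence converges in $\CC$. \qed

\section{Proof of Theorem \ref{thm:I}}\label{sec:I}

We first introduce the relaxed radial problems. For real $n>0$, let $\X_n$ be the set of pairs $(F,b)$ of real functions that are continuous on $[0,\infty)$ and locally absolutely continuous on $(0,\infty)$, with $b(0)=n$. For $K\in[1,\infty]$ put
$$\psi_K(p,q)=\inf\Big\{\frac12\Big(\kappa p^2+\frac{q^2}\kappa\Big):\ \kappa\in\R,\ 1\le\kappa\le K\Big\},$$
$$\G_K(F,b)=\frac n2F(0)^2+\int_0^\infty\Big(\psi_K(p,q)+\frac{h^2}2+U(F)\Big)r\,dr .$$
If $K<\infty$ and $\G_K(F,b)<\infty$, then $F(0)=0$, so this agrees with the earlier definition of $\G_1$. The function $\psi_\infty$ equals $\frac12(p^2+q^2)$ if $|q|\le|p|$, and $|pq|$ otherwise. Hence
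\begin{equation}\label{dual}
\psi_\infty(p,q)=\max_{|\theta|\le1}\Big(\frac12(1-\theta^2)p^2+\theta pq\Big).
\end{equation}
The following result is proved in Subsection \ref{sub:relax}.

\begin{prop}\label{prop:relax}
Let $0<\la<1$.
\begin{itemize}
\item[a)] $\inf_{\X_n}\G_\infty=R(n)$. A minimizer of $\G_\infty$ with $0\le F\le1$ and $F'>0$ a.e.\ is the minimizer of $\G_1$, and the latter satisfies $p>q>0$ a.e.
\item[b)] $R(n)$ is strictly increasing, $R(n)/n$ is strictly decreasing, and $R(n)<n/2$.
\end{itemize}
\end{prop}

\step{First step: $E(\phi,A)\ge2\pi R(n)$ for every field of real degree $n>0$}
Let $f=|\phi|$. Let $1-F(|x|)$ be the symmetric decreasing rearrangement of $(1-f)_+\in H^1(\R^2)$. Choose nested sets $\Sigma_r$ such that
$$|\Sigma_r|=\pi r^2,\qquad\{f<F(r)\}\subset\Sigma_r\subset\{\min(f,1)\le F(r)\};$$
a level set of positive measure is filled by intersecting it with growing discs. Define
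$$b(r)=n-\frac1{2\pi}\int_{\Sigma_r}B .$$
For $r<r'$ we have $4\pi|b(r')-b(r)|^2\le(r'^2-r^2)\int_{\Sigma_{r'}\setminus\Sigma_r}B^2$. Hence $(F,b)\in\X_n$ and
\begin{equation}\label{easy}
\int\Big(\frac{B^2}2+U(f)\Big)\ge2\pi\int_0^\infty\Big(\frac{h^2}2+U(F)\Big)r\,dr+\int_{\{f>1\}}U(f).
\end{equation}

We now choose the function $\theta$ of Lemma \ref{lem:vort}. Put $\theta=1$ on $[0,F(0))$ and $\theta=0$ on $[1,\infty)$. Where $F'(r)>0$, let $\theta(F(r))$ be the maximizer in \eqref{dual} for $(p(r),q(r))$. This defines $\theta$ almost everywhere, and we take a Borel representative. In the notation of that lemma,
\begin{equation}\label{squares}
\frac12|D\phi|^2\ge\frac12(1-\theta(f)^2)|\nabla f|^2+\Xi+\frac12|v-\theta(f)\nabla^\perp f|^2+\Big(\frac12-|k(f)|\Big)|Z|^2 .
\end{equation}
Integrate \eqref{vort}, use Fubini's theorem, and substitute $t=F(r)$. This gives
$$\int\Xi=\int_0^1\theta(t)\,t\Big(2\pi n-\int_{\{f<t\}}B\Big)dt=\pi nF(0)^2+2\pi\int_0^\infty\theta(F)\,pq\,r\,dr .$$
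Let $G(t)=\int_{\min(t,1)}^1\sqrt{1-\theta^2}$. The P\'olya--Szeg\H o inequality for $G(f)$ gives
\begin{equation}\label{PS}
\int(1-\theta(f)^2)|\nabla f|^2\ge2\pi\int_0^\infty(1-\theta(F)^2)\,p^2\,r\,dr .
\end{equation}
Adding these relations and using \eqref{dual}, we obtain
$$E(\phi,A)\ge2\pi\G_\infty(F,b)\ge2\pi R(n).$$
In particular $I(n)=2\pi R(n)$ for integer $n$, and the $n$-vortex is a minimizer.

\step{Second step: uniqueness}
Let $(\phi,A)$ be a minimizer. Then all the inequalities above are equalities, and $f\le1$. The function $f^2$ is real analytic (Subsection \ref{sub:gauge}). It is not constant, since otherwise $F\equiv1$ and $\G_\infty(F,b)\ge n/2>R(n)$. So $\nabla f\ne0$ a.e., and the preimage under $f$ of a null set is null. The set $F(\{F'=0\})$ is null, and equimeasurability therefore gives $F'>0$ a.e.

By Proposition \ref{prop:relax}, $(F,b)$ is the profile of the $n$-vortex, and $\theta(F)=q/p\in(0,1)$ a.e. Hence $G$ is strictly decreasing on $[0,1]$, and the gradient of $G(F(|x|))$ is nonzero a.e. The theorem of Brothers and Ziemer (\cite{BZ}; see also \cite{BF}) states that a function attaining equality in the P\'olya--Szeg\H o inequality is a translate of its rearrangement, provided the gradient of the latter is nonzero a.e. Thus $f=F(|x|)$ after a translation.

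Since $|k|<1/2$, equality in \eqref{squares} after discarding its last two terms gives $Z=0$ and $v=qe_\tau$. Lemma \ref{lem:rec} completes the proof of b).

\step{Third step: compactness and binding}
By the first step, $I(m)\ge2\pi R(m)$ for all real $m>0$, with equality at the integers. So Proposition \ref{prop:relax} b) gives \eqref{hyp1} and \eqref{hyp2}, and a) follows from Theorem \ref{thm:cc}. Statement c) follows because $R(n)/n$ is strictly decreasing. \qed

\section{Proof of Theorem \ref{thm:II}}\label{sec:II}

In this section $\la\ge1$, $N=1$, and $(F,b)$ is the profile of the $1$-vortex. We use the following functions of $r$:
\begin{equation}\label{notation}
s=\frac{rp}F,\quad\Theta=\frac hb,\quad u=r\Theta,\quad z=r^2\Theta,\quad t=\frac{F^2}\Theta,\quad\delta=t-z,\quad L=\frac{\la t}4 .
\end{equation}
The radial equations read
\begin{equation}\label{ode}
rs'=b^2-s^2-\frac\la2r^2Y,\qquad b'=-rh,\qquad h'=-\frac{F^2b}r ,
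\end{equation}
and they imply
\begin{equation}\label{ode2}
r\Theta'=u^2-F^2,\qquad u'=\Theta+u^2-F^2=\Theta(1-\delta).
\end{equation}
We begin with a comparison result that involves no assumption on the degree.

\begin{prop}\label{prop:zero}
Let $(\phi,A)\in\CC$ be a critical point of $E$ with $|\phi|\le1$ and $\phi(0)=0$. Then $E(\phi,A)\ge2\pi R(1)$. Equality holds only if $(\phi,A)$ is gauge equivalent to the $1$-vortex or to its conjugate.
\end{prop}

\begin{proof}
A bar denotes the mean over the circle $|x|=r$, and the index $1$ refers to the vortex. Put
$$V=\frac{|\phi|^2}{F^2},\quad\rho=1-V,\quad a=D_r\phi-\frac pF\phi,\quad Q=|D_\tau\phi|^2,\quad\Omega=Q-q^2V,\quad c=\frac{u^2}{2F^2}.$$
Then $|D_r\phi|^2=|a|^2+FpV_r+p^2V$ and $cq^2=h^2/2$.

\step{First step: three identities}
Since $\dv(Fpe_r)=p^2+q^2-\frac\la2F^2Y$, we have
\begin{equation}\label{id1}
\en-\en_1=\frac12\big(|a|^2+\Omega+B^2-h^2\big)+\frac\la8F^4\rho^2-\frac12\dv(Fp\rho\,e_r).
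\end{equation}
The equation $\frac12\Delta|\phi|^2=|D\phi|^2-\frac\la2|\phi|^2(1-|\phi|^2)$ becomes
\begin{equation}\label{id2}
\frac12\dv(F^2\nabla V)=|a|^2+\Omega-\frac\la2F^4V\rho .
\end{equation}
The stress tensor $\langle D_i\phi,D_k\phi\rangle+(B^2-\en)\delta_{ik}$ of a solution is divergence free. So $T=|D_r\phi|^2-Q+B^2-2U(|\phi|)$ satisfies $(r^2\ov T)'=2r\,\ov{B^2-2U(|\phi|)}$. Subtracting the same relation for the vortex,
$$\big(r^2(\ov T-T_1)\big)'=2r\,\ov{B^2-h^2-\tfrac\la2YF^2\rho-\tfrac\la4F^4\rho^2}.$$
Let $\Gamma=\ov{\Omega-|a|^2+\frac\la4F^4\rho^2}$. By \eqref{ode},
$$r^2\Gamma=s\,rF^2\ov V'+rF^2s'\,\ov\rho+r^2(\ov{B^2}-h^2)-r^2(\ov T-T_1).$$
Differentiate this, using \eqref{id2} and $(rF^2s')'=rF^2(\la sF^2-\la Y-2hb)$. The result is
$$(r^2\Gamma)'=2r\,\ov{s\big(|a|^2+\Omega+\tfrac\la2F^4\rho^2\big)+\tfrac\la4F^4\rho^2+hbF^2V+rBB_r}.$$
With \eqref{ode2} this gives
\begin{equation}\label{id3}
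\frac1r\Big(\frac{z\Gamma}{2F^2}\Big)'=\ov{\frac1t\Big(2s|a|^2+\frac\la4(1+s)F^4\rho^2\Big)+h^2V+\frac u{F^2}BB_r}-\Big(\frac12-c\Big)\Gamma .
\end{equation}

\step{Second step: elimination of the magnetic field}
We write $\simeq$ between two functions whose means differ by a term $\Psi'(r)/r$; these terms are treated in the last step. Adding \eqref{id1} and \eqref{id3},
\begin{align*}
\en-\en_1\simeq{}&\Big(1-c+\frac{2s}t\Big)|a|^2+\frac\la4\Big(\frac{1+s}t+c\Big)F^4\rho^2\\
&+c\,\Omega+h^2V-\frac{h^2}2+\frac{B^2}2+\frac u{F^2}BB_r .
\end{align*}
The equation $\nabla^\perp B=-J$ gives $B_r^2\le F^2VQ$. Therefore
\begin{equation}\label{mag}
\frac{B^2}2+\frac u{F^2}BB_r\ge-\frac{u^2}{2F^4}B_r^2\ge-cVQ=-cV\Omega-\frac{h^2}2V^2 .
\end{equation}
So the second line of the previous formula is at least $c\rho\,\Omega-\frac12h^2\rho^2$. Multiply \eqref{id2} by $c\rho$ and use $F^2c'=u\Theta(1-s-\delta)$:
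$$c\rho\,\Omega\simeq\frac{u^2}4|\nabla\rho|^2+\frac{u\Theta}2(1-s-\delta)\rho\rho_r-c\rho|a|^2+\frac\la2cF^4V\rho^2 .$$
Finally we add
$$0\simeq\tfrac12\dv(u\Theta\rho^2e_r)=\Theta^2(1-\delta)\rho^2+u\Theta\rho\rho_r .$$
Put $\xi=zV$. Since $|\phi|\le1$, we have $0\le\xi\le z/F^2$. We have shown that $\en-\en_1\simeq\mathcal P+\mathcal Q$, where $\mathcal P\ge0$ is the deficit in \eqref{mag} and
$$\mathcal Q=\frac{\delta+2s+\xi/2}t|a|^2+\frac{u^2}4|\nabla\rho|^2+\frac{u\Theta}2(3-s-\delta)\rho\rho_r+\Theta^2M\rho^2,$$
$$M=1-\delta-\frac{b^2}2+L\Big(1+s+\frac z2+\xi\Big).$$

\step{Third step: positivity}
Where $V>0$ we have $|a|^2\ge F^2\rho_r^2/(4V)$. So the first two terms of $\mathcal Q$ are at least $\Theta(6\xi+4\delta+8s)\rho_r^2/(16V)$. Minimizing over $\rho_r$ and using $u^2=z\Theta$, we find
$$\mathcal Q\ge\Theta^2\Big(M-\frac{(3-s-\delta)^2\,\xi}{6\xi+4\delta+8s}\Big)\rho^2 .$$
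This also holds where $V=0$, since there $\rho_r=0$. By Lemma \ref{lem:alg}, the bracket is strictly positive.

\step{Fourth step: boundary terms and equality}
The function $\Psi$ is a linear combination of $z\Gamma/F^2$, $rFp\ov\rho$, $ru^2\ov{\rho\rho_r}$ and $u^2\ov{\rho^2}$. Near the origin $\phi$ is smooth in a suitable gauge, and it vanishes at $0$. Hence $V$, $V_r$ and $z/F^2$ are bounded, and $a\to0$. Moreover $\ov\Omega\to0$, because $|\nabla\phi(0)e_r|^2$ and $|\nabla\phi(0)e_\tau|^2$ have the same mean. So $\Psi(0+)=0$.

For large $r$ we have $|\Psi|\le Cr(\ov\en+\en_1)$, because $u<1$ by Lemma \ref{lem:profile}. This bound is integrable, so $\Psi\to0$ along a sequence of radii. Thus
$$E(\phi,A)-2\pi R(1)=\int(\mathcal P+\mathcal Q)\ge0 .$$

If equality holds, then $\rho=0$ and $a=0$, and \eqref{id2} gives $Q=q^2$. Equality in \eqref{mag} gives $|B|=uq/F=h$. After a possible conjugation, $B=h$ and $J=-\nabla^\perp B=Fqe_\tau$. We conclude by Lemma \ref{lem:rec}.
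\end{proof}

Next we prove a). Let $(\phi_j,A_j)$ be a minimizing sequence for $I(1)$, and put $\hat\phi_j=\phi_j/\max(1,|\phi_j|)$. By the direct method, there is a minimizer $\tilde\phi_j$ of
$$E(\phi,A_j)+\|\phi-\hat\phi_j\|_{L^2}^2 ,$$
and $|\tilde\phi_j|\le1$ by truncation. These changes preserve the degree (Subsection \ref{sub:vort}) and do not increase $E$. Hence $(\tilde\phi_j,A_j)$ is again minimizing. Comparing the energies also gives $\tilde\phi_j-\hat\phi_j\to0$ and $\hat\phi_j-\phi_j\to0$ in $L^2$.

The Euler--Lagrange equation gives $|D\cdot D\tilde\phi_j|\le C$. After any translation, and in the gauge of Subsection \ref{sub:gauge}, $\tilde\phi_j$ is therefore bounded in $W^{2,3/2}_{loc}$, hence locally equicontinuous. Moreover $\inf|\tilde\phi_j|=0$. Otherwise we could apply Lemma \ref{lem:vort} with $\theta=\mathbf 1_{(0,\tau)}$ and $0<\tau<\inf|\tilde\phi_j|$, and since $Z=0$ for $N=1$, the degree would be zero.

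We translate so that $\tilde\phi_j(0)\to0$, and take a weak limit $(\phi,A)$. It satisfies $|\phi|\le1$ and $\phi(0)=0$, and it is a critical point by Subsection \ref{sub:gauge}. By Proposition \ref{prop:zero},
$$2\pi R(1)\le E(\phi,A)\le I(1)\le2\pi R(1).$$
The original sequence has the same weak limit, and no energy is lost. So it converges in $\CC$. This proves a) and the value of $I(1)$.

Finally, let $(\phi,A)$ be any minimizer. Then $|\phi|\le1$, and as above $|\phi|$ is uniformly continuous with infimum $0$. Since $1-|\phi|^2\in L^2$, the infimum is attained. Now b) follows from the equality case of Proposition \ref{prop:zero}. \qed

\section{Appendix I: Review of Gauges and Vorticity}

\subsection{Weak limits and critical points}\label{sub:gauge}
Every field in $\CC$ is gauge equivalent to one with $\dv A=0$, $\|\nabla A\|_{L^2}=\|B\|_{L^2}$ and $\int_{|x|<1}A=0$. In this gauge a sequence of bounded energy is bounded in $H^1_{loc}$. So a subsequence converges weakly in $H^1_{loc}$ and strongly in $L^4_{loc}$. Along it, $X$ converges weakly in $L^2$, and $J$ and $\omega=\curl J+B$ converge in distributions. If the energies converge to the energy of the limit, the convergence holds in $\CC$.

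A weak limit of a minimizing sequence is a critical point. Indeed, a smooth compactly supported perturbation $(\ep\phi',\ep A')$ preserves the degree. The perturbed energy is a quartic polynomial in $\ep$ with bounded coefficients, and it is at least $I(n)$. Its linear coefficient must therefore tend to zero, and it converges to the first variation at the limit.

Critical points solve
$$D\cdot D\phi=-\frac\la2(1-|\phi|^2)\phi,\qquad\nabla^\perp B=-J .$$
When $\dv A=0$, this is a subcritical semilinear elliptic system with polynomial nonlinearity. Its solutions are smooth by bootstrap, and real analytic by \cite{Mo}; see also \cite{JT}.

\subsection{The vorticity}\label{sub:vort}
If $W$ and $\curl W$ belong to $L^1(\R^2)$, then $\int\zeta\curl W=-\int\nabla^\perp\zeta\cdot W$ for every bounded Lipschitz $\zeta$. In particular, two fields with the same $A$ have the same degree if their currents differ by an integrable field and a gradient. This applies to the truncation $\phi/\max(1,|\phi|)$, whose current is $J/\max(1,|\phi|^2)$. It also applies to $\phi+\phi'$ with $\phi',D\phi'\in L^2$, because $\langle i\phi,D\phi'\rangle=\nabla\langle i\phi,\phi'\rangle-\langle iD\phi,\phi'\rangle$.

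Let $f=|\phi|$. On $\{f>0\}$ write
$$D_j\phi=(\partial_jf+iv_j)\frac\phi f+Z_j,\qquad v=\frac Jf,$$
where $Z_j$ is orthogonal to $\phi$ and to $i\phi$. On $\{f=0\}$ we have $D\phi=0$ a.e., and we set $v=0$, $Z=0$. Then
$$|D\phi|^2=|\nabla f|^2+|v|^2+|Z|^2,\qquad\langle iD_1\phi,D_2\phi\rangle=\nabla f\wedge v+\langle iZ_1,Z_2\rangle .$$
The next lemma is a weighted form of the identity behind the bound of \cite{Bo}.

\begin{lem}\label{lem:vort}
Let $\theta:[0,\infty)\to[-1,1]$ be a Borel function vanishing on $[1,\infty)$. Put $H(t)=\int_0^t\theta(t')t'dt'$ and $k(t)=H(t)/t^2$, with $k(0)=0$, so that $|k|\le\frac12$. For $(\phi,A)\in\CC$ let
$$\Xi=\theta(f)\nabla f\wedge v+2k(f)\langle iZ_1,Z_2\rangle,\qquad W=(H(1)-k(f))J .$$
Then $|\Xi|\le\frac12|D\phi|^2$, $|W|\le C|1-f^2||D\phi|$, and
\begin{equation}\label{vort}
H(1)\,\omega=\Xi+(H(1)-H(f))B+\curl W .
\end{equation}
\end{lem}

\begin{proof}
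The bounds follow from the definitions. Since $\omega=\curl J+B$, identity \eqref{vort} is equivalent to
$$\curl(k(f)J)=\Xi-H(f)B .$$
Neither side changes when $\phi$ is replaced by $\phi/\max(1,f)$, so we may assume $f\le1$. If $\theta$ vanishes near $0$, then $k(f)\in H^1_{loc}\cap L^\infty$, while $J\in L^2$ and $\curl J\in L^1_{loc}$. The product rule applies, and $tk'+2k=\theta$ gives the identity. The general case follows by dominated convergence.
\end{proof}

\begin{lem}\label{lem:rec}
Let $(F,b)$ be the profile of the $n$-vortex. If $f=F(r)$, $v=qe_\tau$ and $Z=0$, then $(\phi,A)$ is gauge equivalent to an $n$-vortex.
\end{lem}

\begin{proof}
Put $\eta=e^{-in\vartheta}\phi/F$ and $A'=A-(n-b)\nabla\vartheta\in H^1_{loc}$. Away from the origin $|\eta|=1$ and $\nabla\eta=iA'\eta$, so $\curl A'=0$ a.e. Hence $A'=\nabla\chi$, and $e^{-i\chi}\eta$ is constant.
\end{proof}

\section{Appendix II: Construction and Properties of the Radial Vortices}

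\subsection{The radial minimizers}
For a measurable weight $\kappa:(0,\infty)\to[1,\infty)$, let $\W_\kappa$ be the functional obtained from $\G_K$ by replacing $\psi_K$ with $\frac12(\kappa p^2+q^2/\kappa)$. Replacing $F$ by $\min(|F|,1)$ and $b$ by $\min(b_+,n)$ increases none of these functionals. It strictly decreases them if it changes $|F|$ or $b$. So we assume $0\le F\le1$ and $0\le b\le n$, and these bounds do not restrict the admissible variations.

For $\kappa\equiv1$, the inequality in the next lemma is due to Gustafson and Sigal \cite{GS}.

\begin{lem}\label{lem:weight}
Let $(F,b)$ minimize $\W_\kappa$ on $\X_n$, with finite value and with $F$ nondecreasing. Then $F,b,h>0$ on $(0,\infty)$, and $F\to1$, $h\to0$ at infinity. If $\la<1$, then $\kappa p>q$ a.e.
\end{lem}

\begin{proof}
Let $\nu=1/(\kappa r)$ and $P=\kappa rF'$. Vary $b$ freely, and vary $F$ by compactly supported functions whose derivative is $\nu$ times a bounded function. We find that $P$ and $h$ are locally Lipschitz, with
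$$F'=\nu P,\qquad P'=\Big(\nu b^2-\frac\la2rY\Big)F,\qquad h'=-\nu F^2b .$$
If $F$ vanished at some $r>0$, then $F=P=0$ on $(0,r)$, and $F\equiv0$ by uniqueness for linear equations. This is impossible. A zero of $b$ would be a double zero, which is impossible for the same reason. Finiteness of the energy gives $F\to1$. It also shows that the decreasing function $h$ tends to $0$, so $h>0$.

Now let $\la<1$, and put $d=P-Fb$ and $m=h-\frac\la2Y$. Then $m\to0$ at infinity, and
\begin{equation}\label{dm}
d'=-\nu b\,d+rFm,\qquad m'=\nu Fd-(1-\la)FF' .
\end{equation}
Suppose that $d(r_0)<0$. As long as $d<0$, the function $m$ is strictly decreasing.

If $m(r_0)\le0$, the first equation keeps $d$ negative for all $r>r_0$. Then $m$ cannot tend to $0$, a contradiction.

If $m(r_0)>0$, then going backwards we get $m>0$ and $d\le d(r_0)$ on $(0,r_0)$. So $Fb\ge|d(r_0)|$ there, and finiteness of the energy gives $\nu\in L^1(0,r_0)$. Then $w(r)=\int_{\min(r,r_0)}^{r_0}\nu$ is an admissible variation of $F$. The first variation equals
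$$w(0)\big(nF(0)-P(0+)\big)=-w(0)\,d(0+)>0,$$
again a contradiction.

Hence $d\ge0$. At almost every point of $\{d=0\}$, the equations \eqref{dm} give first $m=0$ and then $F'=0$, so that $d=-Fb<0$. This set is therefore null.
\end{proof}

\begin{prop}\label{prop:radial}
Let $\la,n>0$ and $K<\infty$. Then $\G_K$ has a minimizer on $\X_n$, and for every minimizer $F$ is nondecreasing. For $K=1$ the minimizer is unique.
\end{prop}

\begin{proof}
The function $\psi_K$ is convex in $p$: for $p,q\ge0$ its derivative is $\max(p,\min(q,Kp))$. Moreover $\psi_K\ge\frac12(p^2+q^2/K)$, with equality if $p=0$. A minimizing sequence is bounded in $H^1_{loc}(0,\infty)$ and satisfies $|b-n|\le Cr$. Its limit has finite energy, so $F(0+)=0$, and it is a minimizer by lower semicontinuity.

For a minimizer, $b$ is nonincreasing, since otherwise its running minimum would do better. So the function $y\mapsto y^2b^2/(2Kr^2)+U(y)$ on $[0,1]$ decreases up to a point $y_*(r)$ and increases afterwards, and $y_*$ is nondecreasing in $r$. Suppose that $F(r_1)>F(r_0)>F(r_2)$ with $r_1<r_0<r_2$. If $y_*(r_0)\le F(r_0)$, replace $F$ by $\min(F,F(r_0))$ on $(0,r_0)$. Otherwise replace it by $\max(F,F(r_0))$ on $(r_0,\infty)$. Either change lowers $\G_K$, so $F$ is nondecreasing.

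Let $K=1$. Dilating $r$ gives
\begin{equation}\label{virial}
\int_0^\infty h^2r\,dr=\frac\la4\int_0^\infty Y^2r\,dr .
\end{equation}
We also have $(rFF')'=r(p^2+q^2-\frac\la2F^2Y)$ and $rFF'\ge0$. So $rFF'$ has limits at $0$ and at $\infty$, and both vanish because $FF'$ is integrable. With \eqref{virial}, this shows that every minimizer satisfies
\begin{equation}\label{value}
R(n)=\frac\la4\int_0^\infty(1-F^2)\,r\,dr .
\end{equation}
Given two minimizers, consider the pairs $(\max_iF_i,\min_ib_i)$ and $(\min_iF_i,\max_ib_i)$. The sum of their energies is at most $2R(n)$, so both are minimizers. By \eqref{value}, $F_1=F_2$. Then $b_1=b_2$ by strict convexity in $b$.
\end{proof}

For this minimizer $h'=-F^2b/r$ is integrable near $0$, so $h_0:=h(0)$ is finite. For integer $n$ the field \eqref{radial} therefore belongs to $\CC$. Its vorticity is $-(Yb)'/r$, so its degree is $n$.

\subsection{The relaxed problem for $\la<1$}\label{sub:relax}

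\begin{proof}[Proof of Proposition \ref{prop:relax}]
a) Let $(F,b)$ minimize $\G_K$. Assume either that $K<\infty$, or that $K=\infty$ and $F'>0$ a.e. The weight $\kappa=\min(K,\max(1,q/p))$, equal to $K$ where $p=0$, attains the infimum that defines $\psi_K$. Since $\W_\kappa\ge\G_K$, with equality at $(F,b)$, this pair minimizes $\W_\kappa$. Lemma \ref{lem:weight} gives $\kappa p>q$ a.e. But $\kappa>1$ implies $\kappa p\le q$. Hence $\kappa=1$ and $p>q$ a.e., and $(F,b)$ minimizes $\G_1$. In particular $\min\G_K=R(n)$ for all finite $K$.

It remains to show that $\G_\infty(F,b)\ge R(n)$ for every pair. Multiplying $b$ by a cut-off at a large radius does not increase $q$, and it changes $\int h^2r\,dr$ arbitrarily little. So we may assume that $b$ has bounded support.

Put $F_\ep=\min(F,(r/\ep)^n)$. Where $F_\ep\ne F$, we have $(r/\ep)^n\le\max_{[0,\ep]}F$, and the new value of $\psi_\infty$ is at most $n^2(r/\ep)^{2n}/r^2$. The integral of this bound over that set is at most $\frac n2\max_{[0,\ep]}F^2$. Hence
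$$\limsup_{\ep\to0}\G_\infty(F_\ep,b)\le\G_\infty(F,b).$$
If the right side is finite, then $\G_1(F_\ep,b)<\infty$. By dominated convergence, $\G_\infty(F_\ep,b)=\lim_{K\to\infty}\G_K(F_\ep,b)\ge R(n)$.

\smallskip
b) Let $(F,b)$ be the minimizer for $R(n)$, and let $\kappa>1$ be a constant. The competitor $(F,b/\kappa)$ shows that $R(n/\kappa)<R(n)$. Next put
$$\tilde F(r)=F(r/\sqrt\kappa),\qquad\tilde b(r)=\kappa\,b(r/\sqrt\kappa).$$
Then $(\tilde F,\tilde b)\in\X_{\kappa n}$ and $\W_\kappa(\tilde F,\tilde b)=\kappa R(n)$. Since $p>q$, we have $\kappa\tilde p>\tilde q$, so a smaller weight would give a smaller integrand. By a),
$$R(\kappa n)\le\G_\infty(\tilde F,\tilde b)<\kappa R(n).$$
Finally, the constant pair $(1,n)$ gives $R(n)\le n/2$ for every $n$. This inequality is strict because $R(n)/n$ is strictly decreasing.
\end{proof}

\subsection{The vortex of degree one for $\la\ge1$}
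We use the notation \eqref{notation}. We recall that $F=\alpha r+O(r^3)$ at the origin, with $\alpha>0$, and that this expansion may be differentiated (\cite{Pl,GS}). Thus $s(0)=b(0)=1$ and $\Theta(0)=h_0$.

\begin{lem}\label{lem:profile}
Let $n=1$ and $\la\ge1$. For all $r>0$:
\begin{itemize}
\item[a)] $s\le b\le(1+z/2)^{-1}$ and $1\le2h+F^2\le2h_0$;
\item[b)] $u<F$ and $0<\delta<1$;
\item[c)] $2sF^2\ge Yt$, $Y\le b$ and $\la\ge4h_0^2$;
\item[d)] $s\ge Y$.
\end{itemize}
\end{lem}

\begin{proof}
a) The inequality $s\le b$ is again from \cite{GS}; we recall the argument. With $m=h-\frac\la2Y$,
$$r(s-b)'=-(s+b)(s-b)+r^2m,\qquad rm'=F^2(\la s-b).$$
Suppose $s>b$ at $r_0$. If $m(r_0)\ge0$, then $s>b$ and $m'>0$ for all larger $r$, which contradicts $m\to0$. If $m(r_0)<0$, then $s-b$ is decreasing on $(0,r_0)$, which contradicts $s(0)=b(0)$. So $s\le b$. Consequently $2h+F^2$ is nonincreasing, and it goes from $2h_0$ to $1$. Since $h$ decreases, $1-b\ge r^2h/2=zb/2$.

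\smallskip
b) By \eqref{ode2},
$$(F-u)'=\frac{F(s-1)}r+\Big(\frac1r+F+u\Big)(F-u).$$
If $u\ge F$ at some point, then $u-F$ is positive and increasing afterwards. Then $u'\ge u^2-F^2$ makes $u$ blow up at a finite radius. So $u<F$, that is, $\delta>0$, and $\Theta$ is decreasing.

Next, $u''=(1/r+2u)u'-u/r^2-2Fp$. If $u'\le0$ at some point, then $u'$ is negative and decreasing afterwards, which contradicts $u>0$. So $u'>0$, that is, $\delta<1$.

\smallskip
For c) and d) we use a comparison principle for $\sigma=s/Y$. This function solves $r\sigma'=b^2/Y-\frac\la2r^2+(3F^2-1)\sigma^2$. Let $S$ be either $1/(2\Theta)=r/(2u)$ or the constant $1$. Then
$$r(\sigma-S)'=r^2G_S+(3F^2-1)(\sigma+S)(\sigma-S),$$
where $r^2G_S=b^2/Y-\frac\la2r^2+(3F^2-1)S^2-rS'$. We claim that $\sigma\ge S$ everywhere, provided that
\begin{itemize}
\item[$(*)$] on any interval where $\sigma<S$, if $G_S\le0$ at one point, then $G_S\le0$ at all later points.
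\end{itemize}
Let $(r_1,r_2)$ be a maximal interval on which $w=S-\sigma>0$, and note that $w\le S$. Suppose first that $G_S>0$ throughout. If $r_1>0$, this contradicts $w(r_1)=0$. If $r_1=0$, then $rw'\le-\frac12Sw$ near $0$, so $w$ is unbounded, which is also impossible.

So by $(*)$ we have $G_S\le0$ from some point on, and then $r_2=\infty$. For large $r$ we get $rw'\ge Sw$. If $S=1$, then $w$ is unbounded. If $S=r/(2u)$, then $r/2\le S\le Cr$ for large $r$, and $w$ grows exponentially. Both conclusions contradict $w\le S$, and the claim follows.

\smallskip
c) For $S=1/(2\Theta)$ we compute
$$G_S=\frac bz\Big(\frac hY-\frac Y{4h}\Big)-\frac{\la-1}2,\qquad r\Big(\log\frac Yh\Big)'=2F^2(S-\sigma).$$
The factor $b/z$ is positive and decreasing, and the bracket decreases where $\sigma<S$. Since $\la\ge1$, condition $(*)$ holds. Hence $\sigma\ge1/(2\Theta)$, which is the first inequality. It also follows that $Y/h$ is nonincreasing, so $Y\le h/h_0=b\Theta/h_0\le b$. Inserting $Y\le h/h_0$ in \eqref{virial} gives $\la\ge4h_0^2$.

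\smallskip
d) For $S=1$ we have $G_S=q^2/Y+(3F^2+b^2-1)/r^2-\la/2$. Put $\Lambda=1-b^2-zb^2$. Where $\sigma<1$,
$$\frac{r^3}2G_S'=\frac{F^2b^2}Y(\sigma-1-z)-3F^2(1-s)+\Lambda<\Lambda-F^2\Big(3F^2+\frac{zb^2}Y\Big).$$
At such a point c) gives $\Theta>1/2$, and then $\Theta>1/2$ on all of $(0,r]$. On this interval
$$\Lambda'=rb^2(F^2+u^2)\le2rF^2b^2,\qquad rb\le-2b' .$$
Therefore $\Lambda\le F^2\min\{r^2,2(1-b^2)\}$.

If $Y\ge\frac12$, then $b^2/Y\ge\frac12$, $z>r^2/2$ and $F^2>u^2>r^2/4$, so $3F^2+zb^2/Y>r^2$. If $Y\le\frac12$, then $2(1-b^2)\le2(1-Y^2)\le3F^2$. In both cases $G_S'<0$. So $(*)$ holds, and $\sigma\ge1$.
\end{proof}

We end with the inequality used in Section \ref{sec:II}.

\begin{lem}\label{lem:alg}
Let $n=1$ and $\la\ge1$. For $r>0$ and $0\le\xi\le z/F^2$,
$$1-\delta-\frac{b^2}2+L\Big(1+s+\frac z2+\xi\Big)>\frac{(3-s-\delta)^2\,\xi}{6\xi+4\delta+8s}.$$
\end{lem}

\begin{proof}
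Write $y=F^2=\Theta t$ and $\beta=1-\delta$. By Lemma \ref{lem:profile} we have $\la\ge4h_0^2\ge2h+y\ge1$ and $\la\ge4\Theta^2$. Hence
\begin{equation}\label{L}
4L\ge y(2b+t)\ge t,\qquad Lt\ge y^2,\qquad L\ge y/2,
\end{equation}
where the last bound follows by multiplying $L\ge t/4$ and $L\ge y^2/t$.

By Lemma \ref{lem:profile} c) and d), we have $8s\ge4Y\xi$ and $0<3-s-\delta\le\beta(2+y)+\delta(1+y)$. By the Cauchy--Schwarz inequality, the right side of the claim is at most
$$\frac{\beta^2(2+y)^2}{10-4y}+\frac{\delta(1+y)^2}4\,\xi\ \le\ \beta^2\Big(\frac12+y\Big)+\frac{\delta(1+y)^2}4\,\xi .$$
Here we used $(5y+1)(y-1)\le0$. Since $4L\ge z+\delta$ and $\xi\le z/y$,
$$\Big(\frac{\delta(1+y)^2}4-L\Big)\xi\le\frac{\delta y(2+y)-z}4\,\xi\le\frac{\delta z}4(2+y-z)_+ .$$
Put $\mathcal L=L(1+s+z/2)+(1-b^2)/2$. The claim is thus reduced to
$$\mathcal L>\beta\cdot\beta y+\delta\Big(\frac\delta2+\frac z4(2+y-z)_+\Big).$$
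Since $\beta,\delta>0$ and $\beta+\delta=1$, it suffices to prove
\begin{equation}\label{two}
\mathcal L>\beta y\qquad\text{and}\qquad\mathcal L\ge\frac\delta2+\frac z4(2+y-z)_+ .
\end{equation}

For the first inequality, $s\ge1-y$ and \eqref{L} give
$$\mathcal L\ge L\Big(2-y+\frac z2\Big)>\beta L\Big(2-y+\frac t2\Big)\ge\beta\Big(\frac{y(2-y)}2+\frac{y^2}2\Big)=\beta y .$$

For the second, suppose first that $t\le2$. By \eqref{L} and Lemma \ref{lem:profile} c),
$$4L(1+s)\ge(2b+t)\Big(\frac t2+y\Big(1-\frac t2\Big)\Big)\ge\frac{t(2b+t)}2+t\Big(1-\frac t2\Big)=t(1+b).$$
Moreover
$$\frac{t(1+b)}4+\frac{1-b^2}2-\frac t2=\frac{(1-b)(2+2b-t)}4\ge0 .$$
Hence $\mathcal L\ge t/2+yz/4=\delta/2+z(2+y)/4$.

If $t>2$, then $z>1$, $b<2/3$ and $L\ge t/4>1/2$. So
$$\mathcal L\ge\frac t4+\frac z4+\frac5{18}\ge\frac\delta2+\frac z2,$$
while $(2+y-z)_+\le2$. This proves \eqref{two}.
\end{proof}

\end{document}
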